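\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\bPhi}{\overline{\Phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sgn}{\operatorname{sgn}}

\title{A Simple $O(n^{0.1524})$-Coloring Algorithm for $3$-Colorable Graphs}
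\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that $3$-colorable graphs on $n$ vertices can be colored with $O(n^{0.1524})$ colors in randomized polynomial time. This implies the $O(n^{0.1537})$ bound of Deguchi, Kawarabayashi, Yoneda, and Yoneda (2026).

The algorithm solves one explicit semidefinite program and uses one rounding routine. Its analysis rests on an entropy inequality for two steps of a Markov chain. The proof needs no case split by degree, no combinatorial algorithm for dense graphs, and no computer verification.
\end{abstract}

\section{Introduction}\label{sec:intro}

A proper coloring of a graph gives different colors to the two ends of every edge. Deciding whether three colors are enough is NP-complete~\cite{GJS74}, and it is NP-hard even to find a $5$-coloring of a graph that is promised to be $3$-colorable~\cite{BKO19}. This paper is about the algorithmic side of that promise problem: how few colors can be guaranteed in polynomial time?

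\subsection{Polynomial-Time Coloring of \texorpdfstring{$3$}{3}-Colorable Graphs}

All known guarantees are powers of the number $n$ of vertices. Table~\ref{tab:history} shows how the exponent has decreased.

\begin{table}[ht]
\centering\small
\caption{Selected bounds, with exponents rounded and logarithmic factors omitted. A further preprint claiming the exponent $0.1653$ is reported in~\cite{DKYY26}.}
\label{tab:history}
\medskip
\begin{tabular}{|l|c|l|}
\hline
Paper & Exponent & Main ingredient\\
\hline
\cite{Wig82} & $1/2$ & \textbf{Combinatorial.} Neighborhoods are bipartite.\\
\cite{Blu94} & $3/8$ & \textbf{Combinatorial.} Second neighborhoods.\\
\cite{KMS98} & $1/4$ & \textbf{SDP.} Vector coloring and threshold rounding.\\
\cite{BK97} & $3/14$ & \textbf{Both.} The two preceding methods combined.\\
\cite{ACC06} & $0.2111$ & \textbf{SDP.} Gaussian covers along two-step walks.\\
\cite{Chl07} & $0.2072$ & \textbf{SDP.} The Lasserre hierarchy.\\
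\cite{KT17,KTY24} & $0.2000$, $0.1975$ & \textbf{Combinatorial.} Recursion on cuts in dense graphs.\\
\cite{BHL27} & $0.1954$ & \textbf{SDP.} Three-step walks.\\
\cite{MM26,NT26} & $0.1780$, $0.1751$ & \textbf{SDP.} Longer walks and Ehrhard's inequality.\\
\cite{Ana26} & $0.1740$ & \textbf{SDP.} Longer walks and a variance bound.\\
\cite{DKYY26} & $0.1537$ & \textbf{SDP.} Local maxima, nested cores, and bands.\\
\textbf{This paper} & $0.1524$ & \textbf{SDP.} Entropy of a two-step walk.\\
\hline
\end{tabular}
\end{table}

\paragraph{Splitting by degree.}
Since the work of Karger, Motwani, and Sudan~\cite{KMS98}, each record has combined two algorithms. A combinatorial one handles large minimum degree, and one based on semidefinite programming (SDP) handles small maximum degree. The recent results take the first from Kawarabayashi, Thorup, and Yoneda~\cite{KTY24} and improve the second.

\paragraph{Failed rounding and Gaussian covers.}
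Arora, Chlamt\'a\v{c}, and Charikar~\cite{ACC06} observed that when threshold rounding fails, the edge directions at a typical vertex form a \emph{cover}: a random Gaussian vector is likely to have a large inner product with one of them. Composing covers along walks shows that the walks have many endpoints. Each composition incurs a loss, and the bound on the maximum degree is what controls it.

\paragraph{The previous best proof.}
Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY26} reach $O(n^{0.1537})$ colors in several stages. They lift covers through a sequence of nested cores, and extend this argument to vector $k$-colorings for all real $k>2$. They apply the extension to bands of vertices, using an SDP with exponentially many constraints. An induction then sharpens a Gaussian tail bound, with parameters certified by computer. Finally, they repeat the lifting argument with the sharper bound and invoke~\cite{KTY24}. We know of no other proof of their bound.

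\subsection{Our Results}

Throughout the paper, let
\[
a=\frac{\sqrt5-1}{2},\qquad \alpha=\frac{1}{1+9a}=0.15238\ldots,
\]
and note that $a^2+a=1$. We find a large independent set without any assumption on the degrees.

\begin{theorem}\label{thm:is}
Given a $3$-colorable graph on $n$ vertices, one can sample in polynomial time an independent set $I$ with $\E|I|\ge n^{1-\alpha-o(1)}$.
\end{theorem}

Removing independent sets one after another gives the main theorem of~\cite{DKYY26} with a slightly smaller exponent.

\begin{theorem}\label{thm:coloring}
Fix $C>0$. A $3$-colorable graph on $n$ vertices can be properly colored with $O(n^{0.1524})$ colors in randomized polynomial time, with failure probability at most $n^{-C}$.
\end{theorem}

\begin{proof}
Let $\beta=0.1524>\alpha$. Apply Theorem~\ref{thm:is}, replacing an empty output by a single vertex. For some constant $c>0$ and all $k\ge1$, the expected output size on a $k$-vertex graph is at least $2ck^{1-\beta}$. The size is at most $k$, so it is at least $ck^{1-\beta}$ with probability at least $c/k$.

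Take the best of $n^2$ runs on the uncolored subgraph, give it a new color, and repeat. With probability at least $1-ne^{-cn}$, every round that starts with $k$ vertices colors at least $ck^{1-\beta}$ of them. Then $O(k^\beta)$ rounds reduce $k$ to $k/2$, so $O(n^\beta)$ colors are used in total. For the finitely many $n$ with $ne^{-cn}>n^{-C}$, use exhaustive search.
\end{proof}

Besides textbook facts, the proof of Theorem~\ref{thm:is} quotes two classical results about Gaussian measures: Talagrand's transport inequality and F\"ollmer's entropy formula. Both are stated in Section~\ref{sec:prelim}.

\paragraph{Sources of the ideas.}
The closest earlier algorithm is Chlamt\'a\v{c}'s~\cite{Chl07}; see also the account in~\cite[Section~1.1]{BHL27}. Like that algorithm, ours runs the rounding of~\cite{KMS98} with the matching step of~\cite{ACC06}, and also rounds the vertices whose correlation with a root is at least about $\frac14$. The second step is an SDP version of an idea of Blum~\cite{Blu94}. Weighting edges by their probability of being matched, and following two of them, also comes from this line of work.

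Our SDP has a vector for the sign of each edge. These signs are the increments of the classical height function of a $3$-coloring (see~\cite{Lie67}), and they also underlie a different constraint in~\cite{DKYY26}. Lemma~\ref{lem:labels} is a standard energy-increment argument, akin to correlation rounding~\cite{BRS11,RT12}.

The new ingredient is the entropy inequality of Lemma~\ref{lem:entropy}, which replaces the composition of covers. Its proof follows the method of Lehec~\cite{Leh13}, who derives Shannon's inequality by mixing two Brownian motions and their drifts. One step in it, inequality~\eqref{eq:budget}, is a counterpart of the variance-sensitive estimates in~\cite{NT26,MM26,Ana26,DKYY26}, with mutual information in place of the degree bound.

\subsection{Organization}

Section~\ref{sec:overview} describes the argument informally. Section~\ref{sec:prelim} defines the SDP and states the Gaussian tools. Section~\ref{sec:main} proves Theorem~\ref{thm:is}. Appendix~\ref{sec:precision} deals with numerical precision.

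\section{Overview of Proof}\label{sec:overview}

This section is only motivation, and the proofs do not rely on it.

\paragraph{The algorithm.}
The SDP gives a vector $3$-coloring $\{v_x\}$. We draw a Gaussian vector $g$, select the vertices with $g\cdot v_x\ge t$, where $e^{-t^2/2}=n^{-\alpha}$, and delete a maximal matching from the selected set. We also consider, for each root $r$, the \emph{band} $S_r$ of vertices $y$ with $v_r\cdot v_y\ge\frac14-o(1)$. A band is almost vector $2$-colorable, so the same routine finds an independent set of size $|S_r|n^{-o(1)}$ in it. It remains to show that if the first attempt fails, then some band has $n^{1-\alpha-o(1)}$ vertices.

\paragraph{Proof approach.}
The SDP also gives a unit vector $s_{xy}$ for each directed edge, such that $s_{rx}+s_{xy}$ depends only on the endpoints $r$ and $y$. If the first attempt fails, the matchings define a reversible random walk with two properties. First, two steps from $r$ almost always end in $S_r$. Second, a step from $x$ can be generated from a Gaussian vector $g$ so that $g\cdot s_{xy}$ is about $m=\sqrt3\,t$ or more on average.

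Suppose that the same $g$ could generate both steps, and that their vectors were orthogonal. Then $s_{rx}+s_{xy}$ would have length $\sqrt2$ and inner product $2m$ with $g$. A fixed vector does this with probability about $e^{-m^2}$. So there would be at least about $e^{m^2}=n^{6\alpha}$ endpoints $y$, and $\alpha=\frac17$ would work.

\paragraph{Reusing the Gaussian vector.}
The difficulty is that $g$ is no longer Gaussian once the first step is known. We therefore view $g$ as the endpoint of a Brownian motion. Knowing the first step gives this motion a drift, and subtracting the drift leaves a Brownian motion that is independent of that step. We generate the second step from this motion, mixed with some fresh noise.

The drift may work against the second step. But a drift that does so has extra energy, and by F\"ollmer's formula extra energy means extra entropy in the first step. With the right amount of noise, the gain pays for the loss. The endpoint then has entropy at least $\frac{3a}{2}m^2\approx0.927m^2$, whatever the degrees are.

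\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be $3$-colorable with $n=|V|$, and let $N(x)$ be the neighborhood of $x$. We write $v\cdot w$ and $|v|$ for the Euclidean inner product and norm. Logarithms are natural. Entropy, mutual information, and relative entropy are denoted by $\Ent$, $\Inf$, and $\KL$.

\subsection{The SDP Relaxation}

The SDP asks for three families of unit vectors: $v_x$ for $x\in V$, $s_{xy}$ for each ordered pair of adjacent vertices, and $w_{rx}$ for $r,x\in V$. With the abbreviation $q_{xy}=(4\,v_x\cdot v_y-1)/3$, the constraints are
\begin{align}
v_x\cdot v_y&=-\tfrac12 &&\text{for } xy\in E,\tag{S1}\label{S1}\\
s_{xy}\cdot s_{xz}&=q_{yz} &&\text{for } x\in V \text{ and } y,z\in N(x),\tag{S2}\label{S2}\\
|s_{rx}+s_{xy}-s_{rx'}-s_{x'y}|^2&=0 &&\text{for } r,y\in V \text{ and } x,x'\in N(r)\cap N(y),\tag{S3}\label{S3}\\
|w_{rx}+w_{ry}|^2&=-2(q_{rx}+q_{ry}) &&\text{for } r\in V \text{ and } xy\in E.\tag{S4}\label{S4}
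\end{align}
These are polynomially many linear equations in the Gram matrices of the three families. We may take all vectors in $\R^d$ with $d=n^2$.

The SDP is feasible. Fix a proper coloring $c\colon V\to\mathbb{Z}_3$, and let $v_x$ be the unit vector in the plane at angle $2\pi c(x)/3$. Then \eqref{S1} holds, and $q_{xy}$ is $1$ if $c(x)=c(y)$ and $-1$ otherwise. The other two families are one-dimensional. Let $s_{xy}\in\{-1,1\}$ be congruent to $c(y)-c(x)$ modulo $3$, which gives \eqref{S2}. The sum $s_{rx}+s_{xy}$ is the unique element of $\{-2,0,2\}$ congruent to $c(y)-c(r)$, which gives \eqref{S3}. Finally, let $w_{rx}=q_{rx}$. Both sides of \eqref{S4} equal $0$ if one of $x,y$ has the color of $r$, and $4$ otherwise.

Until Appendix~\ref{sec:precision}, we assume that the SDP is solved exactly.

\subsection{Vector Identities}

For $y\in N(x)$, put
\[
v_{xy}=\tfrac{2}{\sqrt3}\bigl(v_y-(v_x\cdot v_y)v_x\bigr).
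\]
This vector is orthogonal to $v_x$, and it equals $(2v_y+v_x)/\sqrt3$ by \eqref{S1}. Hence, for every $g\in\R^d$ and $t>0$,
\begin{equation}\label{eq:both}
g\cdot v_x\ge t \text{ and } g\cdot v_y\ge t\quad\Longrightarrow\quad g\cdot v_{xy}\ge\sqrt3\,t .
\end{equation}
Expanding gives $v_{xy}\cdot v_{xz}=q_{yz}$ for $y,z\in N(x)$. By \eqref{S2}, the families $\{v_{xy}\}_{y}$ and $\{s_{xy}\}_{y}$ have the same Gram matrix. So there is an orthogonal map $O_x$ of $\R^d$ with
\begin{equation}\label{eq:isometry}
O_xv_{xy}=s_{xy}\qquad\text{for all } y\in N(x).
\end{equation}

\subsection{Gaussian Notation and Bounds}

Let $\gamma$ be the standard Gaussian measure on $\R^d$, and let $\bPhi$ be the upper tail of the standard normal distribution. For $t\ge0$ we have $\Omega(e^{-t^2/2}/(1+t))\le\bPhi(t)\le e^{-t^2/2}$.

\begin{theorem}[Talagrand~\cite{Tal96}]\label{thm:talagrand}
For every probability measure $\nu$ on $\R^d$, there is a coupling of $g\sim\nu$ and $g'\sim\gamma$ with $\E|g-g'|^2\le2\KL(\nu\,\|\,\gamma)$.
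\end{theorem}

\subsection{Brownian Motion and Drifts}

Brownian motions are standard and run over times $\tau\in[0,1]$. They take values in $\R^d$ unless stated otherwise. For $\R^d$-valued random processes, define
\[
\ip{u}{u'}=\E\int_0^1u_\tau\cdot u'_\tau\,d\tau,\qquad \norm{u}^2=\ip{u}{u}.
\]
We treat a random vector as a process that is constant in time, and write $\int u$ for the process $\tau\mapsto\int_0^\tau u_\theta\,d\theta$.

For a filtration $\cF$, let $L^2(\cF)$ be the Hilbert space of progressively measurable processes of finite norm. We call $u\in L^2(\cF)$ the \emph{$\cF$-drift} of a process $W$ if $W-\int u$ is an $\cF$-martingale. We write $[Z;W]$ for the filtration generated at time $\tau$ by the random variable $Z$ and the path $W_{\le\tau}$. Either side of the semicolon may be a list.

\begin{theorem}[F\"ollmer~\cite{Fol85}; see {\cite[Theorem~2]{Leh13}}]\label{thm:follmer}
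Let $W$ be a continuous process whose law $\nu$ is absolutely continuous with respect to the Wiener measure $\nu_0$. There is a process $u$, adapted to the filtration of $W$, such that $W-\int u$ is a Brownian motion in that filtration and $\norm{u}^2=2\KL(\nu\,\|\,\nu_0)$.
\end{theorem}

\begin{corollary}\label{cor:drift}
Let $W$ be a Brownian motion, and let $Z$ be a random variable with finitely many values on the same space. Then $W$ has a $[Z;W]$-drift $u$, the process $W-\int u$ is a $[Z;W]$-Brownian motion, and $\norm{u}^2=2\Inf(W;Z)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:follmer} to the law of $W$ given each value of $Z$, and average.
\end{proof}

\begin{fact}\label{fact:projection}
Let $\cF\subseteq\cG$ be filtrations. If $W$ has $\cF$-drift $u$ and $\cG$-drift $U$, then $u$ is the orthogonal projection of $U$ onto $L^2(\cF)$.
\end{fact}

\begin{proof}
Let $T=h\mathbf{1}_{(\tau,\tau']}$, where $h$ is a bounded $\cF_\tau$-measurable vector. Both $\ip{u}{T}$ and $\ip{U}{T}$ equal $\E[h\cdot(W_{\tau'}-W_\tau)]$. Such processes $T$ span a dense subspace of $L^2(\cF)$.
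\end{proof}

\section{Finding a Large Independent Set from Two-Step Walks}\label{sec:main}

We assume that $n$ is large, and use the parameters in Table~\ref{tab:params}. Note that $\eps=o(1)$ and $L=o(\log n)$.

\begin{table}[ht]
\centering\small
\caption{Parameters of Section~\ref{sec:main}.}
\label{tab:params}
\medskip
\begin{tabular}{lll}
\hline
Symbol & Value & Role\\
\hline
$t$ & $\sqrt{2\alpha\log n}$ & threshold for the whole graph\\
$\eps$ & $1/\log\log n$ & slack in the definition of a band\\
$t'$ & $4\sqrt{\eps\log n}$ & threshold for a band\\
$L$ & $\lceil16\eps^{-6}\rceil$ & number of label bits (analysis only)\\
\hline
\end{tabular}
\end{table}

\subsection{Algorithmic Framework}

The \emph{band} of a vertex $r$ is
\[
S_r=\{y\in V: q_{ry}\ge-2\eps\}.
\]
Algorithm~\ref{alg:main} applies Algorithm~\ref{alg:round} to the whole graph and to each band. It runs in polynomial time. Its output is independent, because the vertices missed by a maximal matching span no edge.

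\begin{algorithm}[H]
\caption{\textsc{Round}$(F,\{z_x\}_{x\in F},\theta)$}\label{alg:round}
\begin{algorithmic}[1]
\State Draw $g\sim\gamma$ and set $R\gets\{x\in F: g\cdot z_x\ge\theta\}$
\State Compute a maximal matching $M(g)$ of $G[R]$ greedily, in a fixed order of the edges
\State \Return the vertices of $R$ not covered by $M(g)$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{\textsc{IndependentSet}$(G)$}\label{alg:main}
\begin{algorithmic}[1]
\State Solve \eqref{S1}--\eqref{S4}
\State $I_0\gets\textsc{Round}(V,\{v_x\}_{x\in V},t)$
\State $I_r\gets\textsc{Round}(S_r,\{w_{rx}\}_{x\in S_r},t')$ for each $r\in V$
\State \Return the largest of these $n+1$ sets
\end{algorithmic}
\end{algorithm}

\subsection{Rounding a Band}

\begin{lemma}\label{lem:band}
For every $r\in V$, we have $\E|I_r|\ge|S_r|\,n^{-o(1)}-1$.
\end{lemma}

\begin{proof}
Each vertex of $S_r$ is selected with probability $\bPhi(t')=n^{-o(1)}$. For an edge $xy$ inside $S_r$, \eqref{S4} gives $|w_{rx}+w_{ry}|^2\le8\eps$. Both ends are selected only if $g\cdot(w_{rx}+w_{ry})\ge2t'$, which has probability at most $\exp(-(2t')^2/(16\eps))=n^{-4}$. So the expected number of matched vertices is at most $1$.
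\end{proof}

\subsection{Failed Rounding and Random Walks}

We now turn a small value of $\E|I_0|$ into a random walk. By \eqref{S2}, a walk $r,x,y$ ends in $S_r$ when $s_{xr}\cdot s_{xy}\ge-2\eps$. To make this likely, we first sort the edges at each vertex into a few classes. The walk will enter and leave $x$ through the same class.

\begin{lemma}\label{lem:labels}
Let $(x_0,x_1)$ be a random ordered pair of adjacent vertices. There is a labeling $\lambda$ of ordered pairs by $\{1,\dots,2^L\}$ with the following property. If $s$ and $s'$ are conditionally independent copies of $s_{x_0x_1}$ given $(x_0,\lambda(x_0,x_1))$, then $\Prb[s\cdot s'<-\eps]\le\eps$.
\end{lemma}

\begin{proof}
Write $s=s_{x_0x_1}$. We define labelings $\lambda_j$ by strings of $j$ signs, starting from the empty string. Given $\lambda_j$, let $Z_j=(x_0,\lambda_j(x_0,x_1))$ and $e_j=\E[s\mid Z_j]$. Let $\kappa_j$ be the largest eigenvalue of the conditional covariance matrix of $s$ given $Z_j$, with unit eigenvector $h_j$. The number $\eta_j=(s-e_j)\cdot h_j$ is a function of $(x_0,x_1)$. Append its sign to $\lambda_j$ to get $\lambda_{j+1}$, with $\sgn(0)=1$.

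We have $|\eta_j|\le2$, and $\sgn(\eta_j)h_j$ is a unit vector determined by $Z_{j+1}$. Hence
\[
\tfrac12\E\kappa_j=\tfrac12\E\eta_j^2\le\E|\eta_j|
=\E\bigl[(e_{j+1}-e_j)\cdot\sgn(\eta_j)h_j\bigr]
\le\bigl(\E|e_{j+1}-e_j|^2\bigr)^{1/2}.
\]
The $e_j$ form a martingale in the unit ball, so $\sum_{j<L}\E|e_{j+1}-e_j|^2\le1$. Thus some $j<L$ has $\E\kappa_j\le2/\sqrt L\le\eps^3/2$. Take $\lambda=\lambda_j$, and write
\[
s\cdot s'-|e_j|^2=(s-e_j)\cdot s'+e_j\cdot(s'-e_j).
\]
Given $Z_j$, the two terms on the right are centered and uncorrelated, and each has variance at most $\kappa_j$. Chebyshev's inequality gives $\Prb[s\cdot s'<-\eps]\le2\E\kappa_j/\eps^2\le\eps$.
\end{proof}

Call a Markov chain $(X_0,X_1,X_2)$ \emph{stationary} if $(X_1,X_2)$ has the same law as $(X_0,X_1)$.

\begin{lemma}\label{lem:walk}
Suppose that $\E|I_0|\le n\bPhi(t)/2$. Then there is a stationary Markov chain $(X_0,X_1,X_2)$ on $V\times\{1,\dots,2^L\}$, whose first coordinates $x_0,x_1,x_2$ form a walk in $G$, such that
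\begin{enumerate}
\item[(i)] $x_2\in S_{x_0}$ with probability at least $1-\eps$;
\item[(ii)] some $\tilde g\sim\gamma$, independent of $X_0$, satisfies $\E[\tilde g\cdot s_{x_0x_1}]\ge\sqrt3\,t-\sqrt{2L+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the call that produces $I_0$, the expected number of matched vertices is $\mu=n\bPhi(t)-\E|I_0|\ge n\bPhi(t)/2$. Define a probability law $\Q$ for a triple $(g,x_0,x_1)$ by
\[
\Q[g\in A,\ x_0=x,\ x_1=y]=\frac1\mu\,\Prb_{g\sim\gamma}[g\in A,\ xy\in M(g)].
\]
We work under $\Q$ from now on. Take $\lambda$ from Lemma~\ref{lem:labels}, and set
\[
X_0=(x_0,\lambda(x_0,x_1)),\qquad X_1=(x_1,\lambda(x_1,x_0)).
\]
Let $X_2$ be a conditionally independent copy of $X_0$ given $X_1$. Since $\Q$ is symmetric in $x_0$ and $x_1$, the pairs $(X_0,X_1)$, $(X_1,X_0)$, and $(X_1,X_2)$ have the same law. So the chain is stationary.

\paragraph{First assertion.}
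Given $X_1=(x_1,\lambda(x_1,x_0))$, the vectors $s_{x_1x_0}$ and $s_{x_1x_2}$ are independent and identically distributed. By symmetry, they have the joint law of $s$ and $s'$ in Lemma~\ref{lem:labels}. Their inner product is $q_{x_0x_2}$ by \eqref{S2}, which proves~(i).

\paragraph{Second assertion.}
Obtain $g^*$ from $g$ by replacing its coordinate along $v_{x_0}$ with an independent standard normal variable. Both $x_0$ and $x_1$ are selected by $g$, and $v_{x_0x_1}$ is orthogonal to $v_{x_0}$. So \eqref{eq:both} gives $g^*\cdot v_{x_0x_1}\ge\sqrt3\,t$.

Fix a state $\omega=(x,\ell)$ with $\pi(\omega)=\Q[X_0=\omega]>0$. The vertex $x$ is matched only if $g\cdot v_x\ge t$. Under $\gamma$, this event is independent of the component of $g$ orthogonal to $v_x$. Therefore, for every Borel set $A$,
\[
\Q[g^*\in A,\ X_0=\omega]\le\frac{\bPhi(t)}{\mu}\,\gamma(A)\le\frac2n\,\gamma(A).
\]
So the law of $g^*$ given $X_0=\omega$ has relative entropy at most $\log\frac{2}{n\pi(\omega)}$ with respect to $\gamma$. Apply Theorem~\ref{thm:talagrand} for each $\omega$. On an enlarged probability space, we obtain $g^\circ\sim\gamma$, independent of $X_0$, with
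\[
\E|g^*-g^\circ|^2\le2\sum_\omega\pi(\omega)\log\frac{2}{n\pi(\omega)}
=2\Bigl(\Ent(X_0)+\log\frac2n\Bigr)\le2L+2 .
\]
Here we used $\Ent(X_0)\le\log(2^Ln)$. The vector $\tilde g=O_{x_0}g^\circ$ also has law $\gamma$ and is independent of $X_0$. By \eqref{eq:isometry} and $|v_{x_0x_1}|=1$,
\[
\E[\tilde g\cdot s_{x_0x_1}]=\E[g^\circ\cdot v_{x_0x_1}]\ge\sqrt3\,t-\sqrt{2L+2}.\qedhere
\]
\end{proof}

\subsection{Entropy after Two Steps}\label{sec:entropy}

The following lemma is the main step of the proof. It does not involve the graph.

\begin{lemma}[Two-step entropy]\label{lem:entropy}
Let $(X_0,X_1,X_2)$ be a stationary Markov chain on a finite set. Let $f$ map pairs of states to the unit ball of $\R^d$, and suppose that $f(X_0,X_1)+f(X_1,X_2)$ is determined by $(X_0,X_2)$. Let $g\sim\gamma$ be independent of $X_0$, and put $m=\E[g\cdot f(X_0,X_1)]$. Then
\[
\Ent(X_2\mid X_0)\ge\frac{3a}{2}\,m^2 .
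\]
\end{lemma}

\paragraph{The coupling.}
Let $K(\omega,h)$ be the conditional law of $X_1$ given $X_0=\omega$ and $g=h$. We rebuild the chain on a new probability space. Take $X_0$ and two Brownian motions $W$ and $\widetilde B$, all independent. Using fresh randomness, draw
\[
X_1\sim K(X_0,W_1).
\]
Let $u$ be the $[X_0,X_1;W]$-drift of $W$ given by Corollary~\ref{cor:drift}, and let $B=W-\int u$. Put $\cF=[X_0,X_1;W,\widetilde B]$ and $b=\sqrt{1-a^2}$. Since $\widetilde B$ is independent of $(X_0,X_1,W)$, the pair $(B,\widetilde B)$ is an $\cF$-Brownian motion in $\R^{2d}$. So is its rotation
\[
W'=aB+b\widetilde B,\qquad W''=bB-a\widetilde B.
\]
Using fresh randomness again, draw
\[
X_2\sim K(X_1,W'_1),
\]
and put $\cG=[X_0,X_1,X_2;W,\widetilde B]$.

Because $W'$ is independent of $(X_0,X_1)$, the triple $(X_0,X_1,X_2)$ has the law of the given chain, and $(X_1,X_2,W')$ has the same law as $(X_0,X_1,W)$. Define the scaled step and its running prediction by
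\[
\xi=m\,f(X_0,X_1),\qquad p_\tau=\E[\xi\mid X_0,W_{\le\tau}].
\]
Each of $u,\xi,p$ is a function of $(X_0,X_1,W)$. Let $u',\xi',p'$ be the same functions of $(X_1,X_2,W')$. The two triples have the same norms and inner products.

We need two properties of this coupling. The first identifies the drifts, and the second turns a good approximation of the total drift into entropy.

\begin{lemma}\label{lem:drifts}
The $\cG$-drift of $W$ is $U=u+au'$. Moreover, every $z\in L^2(\cF)$ satisfies $\ip{z}{u'}=0$ and $\ip{z}{\xi'}=\ip{z}{p'}$.
\end{lemma}

\begin{lemma}\label{lem:information}
Every $T\in L^2([X_0,X_2;W])$ satisfies $2\Ent(X_2\mid X_0)\ge2\norm{u}^2-\norm{U-T}^2$.
\end{lemma}

We deduce Lemma~\ref{lem:entropy} first and prove these two lemmas afterward.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Since $B_1$ is independent of $(X_0,X_1)$, we have $\ip{u}{\xi}=\E[(W_1-B_1)\cdot\xi]=m^2$. The $[X_0;W]$-drift of $W$ is zero, so Fact~\ref{fact:projection} gives $\ip{u}{p}=0$. Also $\ip{\xi}{p}=\norm{p}^2$ and $\norm{\xi}^2\le m^2$. Put
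\[
z=u-\xi+p\in L^2(\cF).
\]
Expanding gives $\norm{z}^2=\norm{u}^2-2m^2+\norm{\xi}^2-\norm{p}^2$, and therefore
\begin{equation}\label{eq:budget}
\norm{u}^2\ge m^2+\norm{p}^2+\norm{z}^2 .
\end{equation}

Take $T=\xi+\xi'-p$. By the hypothesis on $f$, this process lies in $L^2([X_0,X_2;W])$. We have $U-T=z+(au'-\xi')$, so Lemma~\ref{lem:drifts} gives
\begin{align*}
\norm{U-T}^2&=\norm{z}^2-2\ip{z}{p'}+a^2\norm{u'}^2-2a\ip{u'}{\xi'}+\norm{\xi'}^2\\
&\le\norm{z}^2+2\norm{z}\norm{p}+a^2\norm{u}^2+(1-2a)m^2 .
\end{align*}
Insert this into Lemma~\ref{lem:information}, and use $2-a^2=1+a$ and then \eqref{eq:budget}:
\begin{align*}
2\Ent(X_2\mid X_0)&\ge(1+a)\norm{u}^2+(2a-1)m^2-\norm{z}^2-2\norm{z}\norm{p}\\
&\ge3a\,m^2+a\norm{z}^2+(1+a)\norm{p}^2-2\norm{z}\norm{p}\\
&\ge3a\,m^2 .
\end{align*}
The last line is the AM--GM inequality, since $a(1+a)=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drifts}]
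Fix $\tau$. The following four objects are mutually independent: $\cF_\tau$, the increments of $W''$ after $\tau$, the increments of $W'$ after $\tau$, and the fresh randomness used to draw $X_2$. The pair $(X_2,W')$ is determined by the last two together with $(X_1,W'_{\le\tau})$, which is $\cF_\tau$-measurable. This has two consequences.

First, the increments of $W''$ after $\tau$ are independent of $\cG_\tau$. So the $\cG$-drift of $W''$ is zero.

Second, $(X_2,W')$ is conditionally independent of $\cF_\tau$ given $(X_1,W'_{\le\tau})$. Hence $\E[\xi'\mid\cF_\tau]=p'_\tau$, which gives $\ip{z}{\xi'}=\ip{z}{p'}$. It also follows that conditioning a function of $(X_1,X_2,W')$ on $\cG_\tau$ is the same as conditioning it on $(X_1,X_2,W'_{\le\tau})$. So $u'$, which is the $[X_1,X_2;W']$-drift of $W'$, is also its $\cG$-drift.

The $\cF$-drift of $W'$ is zero, so Fact~\ref{fact:projection} gives $\ip{z}{u'}=0$. Finally, $W=aW'+bW''+\int u$ has $\cG$-drift $au'+u$.
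\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:information}]
Since $W$ is independent of $X_0$, Corollary~\ref{cor:drift} gives $\frac12\norm{u}^2=\Inf(W;X_1\mid X_0)$. We bound this quantity in two ways:
\begin{align*}
\tfrac12\norm{u}^2&\le\Ent(X_1\mid X_0)=\Ent(X_2\mid X_0,X_1),\\
\tfrac12\norm{u}^2&\le\Inf(W,X_2;X_1\mid X_0)=\Inf(X_2;X_1\mid X_0)+\Inf(W;X_1\mid X_0,X_2).
\end{align*}
The first line uses stationarity and the Markov property, and the second uses the chain rule. Their sum is
\begin{equation}\label{eq:chain}
\norm{u}^2\le\Ent(X_2\mid X_0)+\Inf(W;X_1\mid X_0,X_2).
\end{equation}

Let $u^{012}$ and $u^{02}$ be the drifts of $W$ in the filtrations $[X_0,X_1,X_2;W]$ and $[X_0,X_2;W]$. Both filtrations are contained in $\cG$. By Lemma~\ref{lem:drifts} and Fact~\ref{fact:projection}, both drifts are orthogonal projections of $U$. Using Corollary~\ref{cor:drift} once more,
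\[
2\Inf(W;X_1\mid X_0,X_2)=\norm{u^{012}}^2-\norm{u^{02}}^2\le\norm{U}^2-\norm{u^{02}}^2=\norm{U-u^{02}}^2\le\norm{U-T}^2 .
\]
Together with \eqref{eq:chain}, this proves the lemma.
\end{proof}

\subsection{Existence of a Large Band}

\begin{proof}[Proof of Theorem~\ref{thm:is}]
Run Algorithm~\ref{alg:main}. If $\E|I_0|>n\bPhi(t)/2=n^{1-\alpha-o(1)}$, we are done. Otherwise, take the chain and the vector $\tilde g$ from Lemma~\ref{lem:walk}. Set $f((x,\ell),(y,\ell'))=s_{xy}$ for $xy\in E$, and $f=0$ elsewhere. By \eqref{S3}, the sum $s_{x_0x_1}+s_{x_1x_2}$ is determined by $(x_0,x_2)$. So Lemma~\ref{lem:entropy} applies with $m\ge(1-o(1))\sqrt3\,t$, and
\[
\Ent(X_2\mid X_0)\ge(9a\alpha-o(1))\log n=(1-\alpha-o(1))\log n .
\]
For an upper bound, reveal first the label of $X_2$, then whether $x_2\in S_{x_0}$, and then $x_2$. By Lemma~\ref{lem:walk}(i),
\[
\Ent(X_2\mid X_0)\le L\log2+\log2+\log\max_r|S_r|+\eps\log n .
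\]
Hence some band has $|S_r|\ge n^{1-\alpha-o(1)}$. For this $r$, Lemma~\ref{lem:band} gives $\E|I_r|\ge n^{1-\alpha-o(1)}$.
\end{proof}

\section{Conclusion}

Threshold rounding of a single SDP colors $3$-colorable graphs with $O(n^{0.1524})$ colors, and walks of length two suffice to prove it. The exponent is determined by the constant $3a/2\approx0.927$ in Lemma~\ref{lem:entropy}.

That constant cannot exceed $1$. Take the simple random walk on a $\Delta$-regular graph of girth at least five, and give its edges orthonormal vectors with $f(y,x)=-f(x,y)$. Choosing $X_1$ to maximize $g\cdot f(X_0,X_1)$ gives $m^2=(2-o(1))\log\Delta$ as $\Delta\to\infty$, while $\Ent(X_2\mid X_0)\le2\log\Delta$. We know of no worse example.

\begin{conjecture}
Under the hypotheses of Lemma~\ref{lem:entropy}, $\Ent(X_2\mid X_0)\ge m^2$.
\end{conjecture}

This would let the analysis of Section~\ref{sec:main} run with $\alpha=\frac17$.

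\section*{Relation to Recent Preprints}

No result of~\cite{NT26,MM26,Ana26,DKYY26} is used in our proofs. The paper~\cite{DKYY26} also proves a rounding theorem for graphs that are only vector $k$-colorable. We neither need nor reprove that theorem, since our SDP relies on an actual $3$-coloring for its feasibility.

\appendix

\section{Treatment of Approximate Constraints}\label{sec:precision}

Minimize the largest violation of \eqref{S1}--\eqref{S4} over triples of positive semidefinite matrices with unit diagonal. The optimum is zero. So the ellipsoid method~\cite{GLS88} finds, in polynomial time, Gram matrices of unit vectors that satisfy every constraint up to an additive error $\delta=n^{-10}$. The constraints enter the analysis in four places.

\paragraph{Lemma~\ref{lem:band}.}
The bound $8\eps$ becomes $8\eps+\delta\le16\eps$. An edge is then selected with probability at most $n^{-2}$, which is enough.

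\paragraph{Lemma~\ref{lem:walk}(i).}
If $s_{x_1x_0}\cdot s_{x_1x_2}\ge-\eps$, then $q_{x_0x_2}\ge-\eps-\delta\ge-2\eps$, so again $x_2\in S_{x_0}$.

\paragraph{Lemma~\ref{lem:walk}(ii).}
By its definition, $v_{xy}$ is still exactly orthogonal to $v_x$. Its norm is $1+O(\delta)$, and \eqref{eq:both} holds with $\sqrt3-O(\delta)$ in place of $\sqrt3$. The Gram matrices of $\{v_{xy}\}_y$ and $\{s_{xy}\}_y$ differ by $O(n\delta)$ in operator norm, so their square roots differ by $O(\sqrt{n\delta})$ \cite[Theorem~X.1.1]{Bha97}. Each family is isometric to the columns of the corresponding square root. Hence some orthogonal $O_x$ has $|O_xv_{xy}-s_{xy}|=O(\sqrt{n\delta})$ for all $y\in N(x)$. Since $\E|g^\circ|\le\sqrt d=n$, the bound in~(ii) decreases by $o(1)$.

\paragraph{Lemma~\ref{lem:entropy}.}
The sum $s_{x_0x_1}+s_{x_1x_2}$ is now within $\sqrt\delta$ of a function of $(x_0,x_2)$. So $T$ is within $m\sqrt\delta$ of a process in $L^2([X_0,X_2;W])$, and we apply Lemma~\ref{lem:information} to that process instead. We have $\norm{u}^2\le2\Ent(X_1)=O(\log n)$. By \eqref{eq:budget}, both $m$ and $\norm{U-T}$ are therefore $O(\sqrt{\log n})$. The entropy bound decreases by $O(\sqrt\delta\log n)=o(1)$.

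\medskip
Finally, Algorithm~\ref{alg:round} uses $g$ only to compare standard normal variables with a threshold. Computing these variables to polynomially many bits changes the outcome with exponentially small probability.

\end{document}
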